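# The range of the complex Monge–Ampère operator beyond doubling weights, and counterexamples to Kołodziej's subsolution problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the Monge–Ampère measures of potentials of finite weighted energy for every superlinear convex weight, with no upper growth restriction, and also those of bounded potentials. This holds in big classes with prescribed singularities. On projective manifolds of dimension at least two, we show that the earlier criteria of Do–Vu and Darvas–Di Nezza–Lu hold exactly for doubling weights, and that the range is not convex for any other weight. The same construction answers negatively Kołodziej's bounded subsolution problem on compact manifolds and his continuous subsolution problem on the ball.

## 1. Introduction

Let $(X,\omega)$ be a connected compact Kähler manifold of dimension $n$, with $\int_X\omega^n=1$. Let $\theta$ be a smooth closed real $(1,1)$-form in a big class. Write $\theta_u^n$ for the non-pluripolar product $\langle(\theta+dd^cu)^n\rangle$. Fix a model potential $\phi=P_\theta[\phi]$ with $\int_X\theta_\phi^n=1$. The *Kähler case* is $\theta=\omega$, $\phi=0$.

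Let $\mathcal E$ be the set of $\theta$-psh functions $u\le\phi$ with $\sup_Xu=0$ and $\int_X\theta_u^n=1$. Put $\hat u=\phi-u$, so that $0\le\hat u\le-u$. Let $\mathcal E_\infty$ consist of those $u\in\mathcal E$ with $\hat u$ bounded.

A *weight* is a continuous nondecreasing function $h:[0,\infty)\to[0,\infty)$ with $h(0)=0$ and $h(\infty)=\infty$. In the notation of [DV], $h(t)=-\chi(-t)$. Put
$$E_h(u)=\int_Xh(\hat u)\,\theta_u^n,\qquad \mathcal E_h=\{u\in\mathcal E:E_h(u)<\infty\},\qquad \mathcal R_h=\{\theta_u^n:u\in\mathcal E_h\}.$$
For $h(t)=t$ we write $E_1$ and $\mathcal E_1$. We call $h$ *doubling* if $\limsup_{t\to\infty}h(2t)/h(t)<\infty$.

### Previous results

Guedj–Zeriahi [GZ] described $\mathcal R_h$ for power weights. Do–Vu [DV] treated concave weights, and convex weights with $th'\le Mh$. They deduced that $\mathcal R_h$ is convex and stable under domination. The strongest result I know is the following.

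**Theorem 0** (Darvas–Di Nezza–Lu [DDL3, Theorem 1.4]). *Suppose $h(ct)\le c^Mh(t)$ for some $M\ge1$ and all $c\ge1$, $t\ge0$. For a probability measure $\mu$ with $\mu(\phi=-\infty)=0$, the following are equivalent:*

- *$\mu\in\mathcal R_h$;*
- *$h(\hat\psi)\in L^1(\mu)$ for all $\psi\in\mathcal E_h$;*
- *with $\lambda=M/(M+1)$, there is $A$ such that*
$$\int_Xh(\hat\psi)\,d\mu\le A\big(E_h(\psi)^\lambda+1\big)\quad\text{for all }\psi\in\mathcal E_h.\tag{1.1}$$

All these weights are doubling. For faster weights and for bounded potentials, sufficient conditions are given in [BGZ, K98].

At the bounded end of the scale, Kołodziej asked two questions.

* **[DGZ, Question 15].** If a probability measure satisfies $\mu\le C\omega_u^n$ with $u$ bounded, is its potential bounded? The approach in [K05] has a gap, as reported in [DGZ]. A positive answer was claimed in the preprint [V]. Inequality (2.5) there does not follow from the preceding line, since absorbing the term $Cp^CE_p^{p/(p+1)}$ costs $(Cp^C)^{p+1}$.
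* **[DGZ, Question 14].** Does a continuous subsolution of the Dirichlet problem yield a continuous solution? This holds under a Dini-type condition [KN], and under symmetry assumptions [HDLH]. The latter paper records the general problem as unsettled.

### New results

The first theorem removes the growth restriction. Given a probability measure $\mu$ and $\psi\in\mathcal E$, define the *deficit* $\delta_\psi:X\to[0,1]$ by
$$(\mu-\theta_\psi^n)^+=\delta_\psi\,\mu .$$

**Theorem A.** *Let $\mu$ be a probability measure with $\mu(\phi=-\infty)=0$.*

1. *Let $h$ be any convex weight with $h(t)/t\to\infty$, and let $h^*(s)=\sup_{t\ge0}(st-h(t))$. Then $\mu=\theta_\varphi^n$ for some $\varphi\in\mathcal E_h$ if and only if there is $A$ such that*
$$\int_X\hat\psi\,d\mu\le E_1(\psi)+\varepsilon\Big(A+\int_Xh^*(\delta_\psi/\varepsilon)\,d\mu\Big)\quad\text{for all }\psi\in\mathcal E_\infty,\ \varepsilon>0.$$
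*The least such $A$ is $E_h(\varphi)$.*
2. *We have $\mu=\theta_\varphi^n$ for some $\varphi\in\mathcal E_\infty$ if and only if there is $A\ge0$ such that*
$$\int_X\hat\psi\,d\mu\le E_1(\psi)+A\int_X\delta_\psi\,d\mu\quad\text{for all }\psi\in\mathcal E_\infty.$$
*The least such $A$ is $\sup\hat\varphi$.*

Unlike (1.1), these conditions are not linear in $\mu$. The next theorem shows that this is unavoidable. It also determines all weights for which the theorem of Do–Vu holds.

**Theorem B.** *Consider the Kähler case, with $X$ projective and $n\ge2$. For an arbitrary weight $h$, the following are equivalent.*

* (a) *$h$ is doubling.*
* (b) *For some $\lambda\in(0,1)$, $\mathcal R_h$ is the set of probability measures satisfying (1.1) for some $A$.*
* (c) *$\mathcal R_h$ is the set of probability measures that integrate $h(-\psi)$ for all $\psi\in\mathcal E_h$.*
* (d) *$\mathcal R_h$ is convex.*
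* (e) *Every probability measure $\mu\le C\mu_0$ with $\mu_0\in\mathcal R_h$ belongs to $\mathcal R_h$.*

Both of Kołodziej's questions have negative answers.

**Theorem C.** *Let $X$ be projective and $n\ge2$. There are continuous $\omega$-psh functions $u_1,\dots,u_K$ such that the probability measure*
$$\mu=\frac1K\sum_i\omega_{u_i}^n\le K^{n-1}\omega_u^n,\qquad u=\frac1K\sum_iu_i,$$
*has an unbounded potential. Moreover, for every $\varepsilon>0$ there are a bounded $\omega$-psh function $v$ and a probability measure $\mu'\le(1+\varepsilon)\omega_v^n$ with unbounded potential.*

**Theorem D.** *Let $\mathbb B\subset\mathbb C^n$ be a ball, $n\ge2$. There are $u\in\mathrm{PSH}(\mathbb B)\cap C(\overline{\mathbb B})$ vanishing on $\partial\mathbb B$ and a compactly supported measure $\mu\le(dd^cu)^n$ such that the bounded solution of $(dd^c\varphi)^n=\mu$ with zero boundary values is discontinuous.*

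I do not prove Theorems B and C on non-projective Kähler manifolds.

Theorem A follows from a short duality argument. The main work is the construction behind Theorems B–D. On a polydisc we find a psh function within bounded distance of a function of one variable, whose Monge–Ampère measure nevertheless has a Dirichlet potential of depth about $N$. We map the polydisc onto a thin tube around a rational curve, chosen so that the Fubini–Study potential absorbs $L$ times the one-variable function. The resulting measure has a subsolution of size $O(L)$, while a fixed multiple of it forces depth $NL$. The parameters $N$ and $L$ are independent.

## 2. Standard tools

We use $dd^c=\frac i\pi\partial\bar\partial$. All Monge–Ampère measures are non-pluripolar products. These are plurifine local and multilinear, so $(T+T')^n\ge T^n+T'^n$ for closed positive $(1,1)$-currents. For these facts and (T1)–(T2), see [BEGZ, GZb].

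**(T1)** (Demailly's inequality.) If $u\le v$ are locally bounded psh functions, then $\mathbf 1_{\{u=v\}}(dd^cu)^n\le(dd^cv)^n$.

**(T2)** (Comparison principle.) Let $G\Subset\mathbb C^n$ be open. Let $w$ be bounded and psh on $G$, and let $\Phi$ be psh and bounded above. If $\limsup_{z\to\partial G}(\Phi-w)\le0$ and $(dd^c\Phi)^n\ge(dd^cw)^n$, then $\Phi\le w$.

For bounded $\Phi$ this is due to Bedford–Taylor. In general, replace $\Phi$ by $\max(\Phi,w)$, which satisfies the same hypotheses by locality and (T1).

The following global facts are in [DDL1, DDL2, DDL3].

**(T3)** Every non-pluripolar probability measure equals $\theta_\varphi^n$ for a unique $\varphi\in\mathcal E$, called its *potential*. A less singular $\theta$-psh function has at least as much total mass as a more singular one.

**(T4)** For $u,v\in\mathcal E+\mathbb R$ we have $\theta_v^n(u<v)\le\theta_u^n(u<v)$. If the right side vanishes, then $u\ge v$.

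**(T5)** Suppose that $\theta$-psh functions $u_j$ converge to $u$ in $L^1$ and $\theta_{u_j}^n\ge f_j\mu$, where $\mu$ is non-pluripolar and $0\le f_j\to f$ in $L^1(\mu)$. Then $\theta_u^n\ge f\mu$.

## 3. Proof of Theorem A

Necessity rests on the familiar monotonicity of the Monge–Ampère operator. Sufficiency is a version of Minty's perturbation argument for monotone operators.

**Necessity.** Let $\mu=\theta_\varphi^n$ with $\varphi\in\mathcal E_1$; this covers both parts. Let $\psi\in\mathcal E_\infty$. The function $\hat\varphi-\hat\psi=\psi-\varphi$ is bounded below. By (T4),
$$\theta_\psi^n(\psi-\varphi>t)\le\mu(\psi-\varphi>t)\qquad(t\in\mathbb R).$$
Integrating in $t$ gives $\int(\hat\varphi-\hat\psi)\theta_\psi^n\le\int(\hat\varphi-\hat\psi)d\mu<\infty$. Hence
$$\int\hat\psi\,d\mu-E_1(\psi)\le\int\hat\varphi\,(\mu-\theta_\psi^n)\le\int\hat\varphi\,\delta_\psi\,d\mu .$$
This gives the inequality in part 2 with $A=\sup\hat\varphi$. Since $\hat\varphi\delta_\psi\le\varepsilon\big(h(\hat\varphi)+h^*(\delta_\psi/\varepsilon)\big)$, it also gives the inequality in part 1 with $A=E_h(\varphi)$.

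**Sufficiency.** Both hypotheses have the form
$$\int\hat\psi\,d\mu\le E_1(\psi)+\varepsilon\Big(A_0+\int k(\delta_\psi/\varepsilon)\,d\mu\Big),\tag{3.1}$$
with $k$ finite and nondecreasing. In part 1, $k=h^*$ and $A_0=A$. In part 2, $k(s)=As$ and $A_0=0$.

Let $\psi\in\mathcal E_1$ and put $\psi_l=\max(\psi,\phi-l)\in\mathcal E_\infty$. The probability measures $\theta_{\psi_l}^n$ and $\theta_\psi^n$ agree on $\{\hat\psi<l\}$. Therefore
$$E_1(\psi_l)=\int\min(\hat\psi,l)\,\theta_\psi^n\nearrow E_1(\psi).$$
Applying (3.1) to $\psi_l$ with $\varepsilon=1$ shows that $\hat\psi\in L^1(\mu)$. By Theorem 0 for the weight $t$, we get $\mu=\theta_\varphi^n$ with $\varphi\in\mathcal E_1$. Also $\delta_{\psi_l}=\delta_\psi$ $\mu$-a.e. on $\{\hat\psi<l\}$. By dominated convergence, (3.1) holds for all $\psi\in\mathcal E_1$.

Fix a bounded Borel function $g\ge0$ and $\eta>0$. Put $m=\int g\,d\mu$. Let $\sigma$ be the normalized restriction of $\omega^n$ to $\{\varphi>-\eta\}$, a set of positive volume. For small $\varepsilon>0$, the probability measure
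$$(1-\varepsilon g)\mu+\varepsilon m\sigma$$
integrates $\hat\psi$ for every $\psi\in\mathcal E_1$. By Theorem 0, its potential $\varphi_\varepsilon$ lies in $\mathcal E_1$. Its deficit is at most $\varepsilon g$. Applying (3.1) to $\varphi_\varepsilon$ and dividing by $\varepsilon$, we get
$$\int g\hat\varphi_\varepsilon\,d\mu\le m\int\hat\varphi_\varepsilon\,d\sigma+A_0+\int k(g)\,d\mu.$$

Let $\varepsilon\to0$ along a sequence. Any $L^1$ cluster point $\psi$ of $(\varphi_\varepsilon)$ satisfies $\sup\psi=0$, $\psi\le\phi$ and, by (T5), $\theta_\psi^n\ge\mu$. By (T3), $\psi=\varphi$. Thus $\varphi_\varepsilon\to\varphi$ in $L^1$. It follows that $\limsup\varphi_\varepsilon\le\varphi$ everywhere and that $\int\hat\varphi_\varepsilon d\sigma\to\int\hat\varphi\,d\sigma\le\eta$. Using Fatou's lemma and then letting $\eta\to0$, we obtain
$$\int\big(g\hat\varphi-k(g)\big)\,d\mu\le A_0.$$

In part 1, take $g=h'_+(\min(\hat\varphi,l))$. Then $g\hat\varphi-h^*(g)\ge h(\min(\hat\varphi,l))$, and $l\to\infty$ gives $E_h(\varphi)\le A$.

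In part 2, take $g=\mathbf 1_{\{\hat\varphi>A\}}$. Then $\mu(\hat\varphi>A)=0$, so $\varphi\ge\phi-A$ by (T4). ∎

## 4. Rational curves with almost radial potential

**Definition.** Let $N\in\mathbb N$, $L>0$ and $B\ge1$. An *$(N,L,B)$-curve* consists of positive integers $m_1,\dots,m_{2N}\le B$ with $m_{k+1}\ge2m_k$, an integer $1\le d\le BL$, and a pair $F=(P,Q)$ of polynomials of degree less than $d$, subject to two conditions. With
$$b_k(\zeta)=(1+m_k\log|\zeta|)^+,\qquad p=\sum_{k=1}^{2N}b_k,$$
these are
$$\big|\log\|F\|-Lp\big|\le6L\quad\text{on }\overline{\mathbb D},\tag{4.1}$$
$$\|F\|\le e^{BL}|Q|\quad\text{on each circle }\log|\zeta|=-1/m_k.\tag{4.2}$$

Put $L_0=\frac12\log2$.

**Lemma 1.** *Fix $N$.*

* (i) *For each $0<L\le L_0$ there is, for some $B$, an $(N,L,B)$-curve with $|P(0)|\le L|Q(0)|$.*
* (ii) *There is $B=B(N)$ such that an $(N,L,B)$-curve exists for every positive integer multiple $L$ of $L_0$.*

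The proof uses a recursion of Rudin–Shapiro type. Adding a high-frequency orthogonal term is also a standard device in constructions of proper holomorphic maps.

*Proof.* Define $\alpha\in(0,1]$ by $L=\frac12\log(1+\alpha^2)$, and start with $F=(0,1)$.

Suppose $F=(P,Q)$ has degree at most $e$ and no zero on $\overline{\mathbb D}$. Put $P^*(\zeta)=\zeta^e\overline{P(1/\bar\zeta)}$, define $Q^*$ likewise, and let $G=(-Q^*,P^*)$. On the unit circle, $G\perp F$ and $\|G\|=\|F\|$. Hence
$$\|F+\alpha\zeta^mG\|^2-(1+\alpha^2|\zeta|^{2m})\|F\|^2=2\alpha\operatorname{Re}\big(\zeta^m\langle G,F\rangle\big)+\alpha^2|\zeta|^{2m}\big(\|G\|^2-\|F\|^2\big)$$
tends to $0$ uniformly on $\overline{\mathbb D}$ as $m\to\infty$.

Replace $F$ by $F+\alpha\zeta^mG$ a total of $2N$ times, with sufficiently large exponents $m_k$ satisfying $m_{k+1}\ge2m_k$. We obtain $F$ with $F(0)=(0,1)$ and
$$\Big|\log\|F\|-L\sum_k\kappa(x_k)\Big|\le L,\qquad x_k=-m_k\log|\zeta|,\qquad\kappa(x)=\frac{\log(1+\alpha^2e^{-2x})}{\log(1+\alpha^2)}.$$
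For $x>0$ we have $e^{-2x}\le\kappa(x)\le\min(1,2e^{-2x})$, and hence $|\kappa(x)-(1-x)^+|\le\min(x,1/x)$. For $0<|\zeta|<1$, the inequality $x_{k+1}\ge2x_k$ gives $\sum_k\min(x_k,1/x_k)\le4$. So (4.1) holds with $5L$ in place of $6L$.

The images of the $2N$ circles under $P/Q$ have measure zero in $\mathbb P^1$. After composing $F$ with a unitary matrix close to the identity, $Q$ has no zero on these circles and $|P(0)|\le L|Q(0)|$. Taking $B$ large proves (i).

For (ii), take the pair just built for $L_0$ and put $F_\ell=(P^\ell,Q^\ell)$. Then $e^{-\ell L_0}\|F\|^\ell\le\|F_\ell\|\le\|F\|^\ell$. With $\ell d$ in place of $d$, this is an $(N,\ell L_0,B)$-curve with the same $B$. ∎

## 5. The building block

From now on $n\ge2$. On $\mathbb C^n\subset\mathbb P^n$ put $\rho(Z)=\frac12\log(1+\|Z\|^2)$. Let $\omega_0=dd^c\rho$ be the Fubini–Study form, and let $e_2=(0,1,0,\dots,0)$. Fix an integer $K\ge1$ and put
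$$D=3K+18.$$

**Proposition 2.** *Let $N\ge D$, $B\ge1$ and $0<\varepsilon\le1/(nB^2)$. There is $M_*=M_*(n,K,N,B,\varepsilon)>0$, independent of $L$, with the following property. For each $(N,L,B)$-curve and each $M\in(0,M_*]$ there exist:*

- *an open set $\Omega\subset\{Z\in\mathbb C^n:|Z_1|<\varepsilon B\}$;*
- *nonzero positive measures $\nu^1,\dots,\nu^K$, compactly supported in $\Omega$, whose sum $\nu$ has mass $M$;*
- *a compact set $S\subset\mathbb P^n$ with $\nu(S)\ge M/(NB^n)$, containing $\frac{P(0)}{Q(0)}e_2$ if $Q(0)\neq0$;*
- *continuous functions $u^1,\dots,u^K$ on $\mathbb P^n$.*

*They satisfy:*

1. *$\max\{-DL,\ \varepsilon(\log|Z_1|-\rho)\}\le u^i\le0$.*
2. *$u^i$ is $2\omega_0$-psh, and it is $\varepsilon\omega_0$-psh outside a compact subset of $\Omega$.*
3. *$(2\omega_0+dd^cu^i)^n\ge K^n\nu^i$.*
4. *Let $O\subset\mathbb P^n$ be open, possibly all of $\mathbb P^n$. Let $\psi\le0$ be $\omega_0$-psh on $O$, with $(\omega_0+dd^c\psi)^n\ge8^n\nu$ on $O$ and $\limsup\psi\le-4NL$ at every point of $\partial O$. Then $\psi\le-NL$ on $S\cap O$.*

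*Proof.* **Step 1: the tube.** Put $r=e^{-DL/\varepsilon}$. Since $BL\ge1$, we have $r\le\varepsilon/L\le\varepsilon B\le L/n$. Write points of $\overline{\mathbb D}^n$ as $\xi=(\xi_1,\dots,\xi_n)$, and regard $P,Q,b_k,p$ as functions of $\xi_1$. Define
$$\Gamma(\xi)=r\xi+\frac PQ\,e_2.$$
This is a holomorphic map to $\mathbb P^n$, with nowhere vanishing lift $\tilde\Gamma=(Q,\ rQ\xi+Pe_2)$. It maps $\mathbb D^n\setminus\{Q=0\}$ biholomorphically onto an open set $\Omega\subset\{Z\in\mathbb C^n:|Z_1|<r\}$. Put
$$H=\log\|\tilde\Gamma\|=\rho\circ\Gamma+\log|Q|.$$
Then $dd^cH=\Gamma^*\omega_0$. As $\rho$ is $1$-Lipschitz, $|H-\log\|F\||\le r\sqrt n\le L$. So (4.1) and (4.2) give
$$|H-Lp|\le7L\quad\text{on }\overline{\mathbb D}^n,\tag{5.1}$$
$$\varepsilon\rho\circ\Gamma\le\varepsilon(B+1)L\le L\quad\text{where }\log|\xi_1|=-1/m_k.\tag{5.2}$$

**Step 2: a global barrier.** The polynomial $R(Z)=Q(Z_1/r)Z_2-P(Z_1/r)$ has degree at most $d$. By (4.1) and the maximum principle,
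$$\|F(\zeta)\|\le e^{(2N+6)L}\max(1,|\zeta|)^{d-1}.$$
Hence $\log|R|\le d\rho+c$, where $c=(2N+6)L+(d-1)\log(1/r)$. On the tube, $R\circ\Gamma=rQ\xi_2$. Since $-7L-\rho\circ\Gamma\le\log|Q|\le(2N+6)L$, we get
$$\log|\xi_2|-(d+1)\rho\circ\Gamma-c'\le(\log|R|-d\rho-c)\circ\Gamma\le\log|\xi_2|,$$
where $c'=(2N+13)L+d\log(1/r)$.

Put $\eta_2=\min\{\varepsilon/(d+1),\,L/c'\}$, and $\eta_l=\varepsilon/D$ for $l\ge3$. Define
$$\Psi_1=\varepsilon(\log|Z_1|-\rho),\qquad\Psi_2=\eta_2(\log|R|-d\rho-c),\qquad\Psi_l=\eta_l(\log|Z_l|-\rho)\quad(l\ge3).$$
These extend to nonpositive $\varepsilon\omega_0$-psh functions on $\mathbb P^n$. On $\overline{\mathbb D}^n\setminus\{Q=0\}$ they satisfy
$$\Psi_1\circ\Gamma\le-DL,\qquad\eta_l\log|\xi_l|-L-\varepsilon\rho\circ\Gamma\le\Psi_l\circ\Gamma\le\eta_l\log|\xi_l|\quad(l\ge2).\tag{5.3}$$
The function $\Psi=\max\{-DL,\Psi_1,\dots,\Psi_n\}$ is continuous, nonpositive and $\varepsilon\omega_0$-psh on $\mathbb P^n$.

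**Step 3: the measures.** Put $s_1=1$ and choose $0<s_l\le\eta_l/(DBL)$ for $l\ge2$. For $1\le k\le N$ define
$$y=\max_ls_l\log|\xi_l|,\qquad g_k=(1+m_ky)^+,\qquad W=\sum_{k=1}^Ng_k.$$
Let $\tau_k$ be the Haar probability measure on the torus
$$T_k=\{s_l\log|\xi_l|=-1/m_k\text{ for all }l\}.$$
By (4.2), $T_k$ avoids $\{Q=0\}$. By (5.3) and $m_k\le B$,
$$\Psi\circ\Gamma=-DL\quad\text{on every }T_k.\tag{5.4}$$

Write $s=s_1\cdots s_n$, $\Sigma_k=m_1+\dots+m_k\le2m_k$ and $\Sigma_0=0$. Then
$$\beta_k:=(dd^cg_k)^n=s\,m_k^n\tau_k,\qquad(dd^cW)^n=s\sum_{k=1}^N(\Sigma_k^n-\Sigma_{k-1}^n)\tau_k\le2^n\sum_{k=1}^N\beta_k.\tag{5.5}$$
Indeed, the Monge–Ampère mass of a bounded toric psh function is $n!$ times the volume of its subdifferential in logarithmic coordinates. For $W$, the subdifferential at $T_k$ is $\{q\in\mathbb R_{\ge0}^n:\Sigma_{k-1}\le\sum q_l/s_l\le\Sigma_k\}$, and all other points together contribute volume zero. The computation for $g_k$ is the same.

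Let $J_i=\{1\le k\le N:k\equiv i\bmod K\}$, and put
$$\nu^i=L^n\,\Gamma_*\sum_{k\in J_i}\beta_k,\qquad S=\Gamma(\{y\le-1/m_1\}).$$
The set $S$ contains $\Gamma(0)$ and $\Gamma(T_1)$. It therefore carries at least the fraction $1/(NB^n)$ of the mass of $\nu$.

When all $s_l$ take their largest allowed values, the mass of $\nu$ is at least $L\eta_2\cdots\eta_n(DB)^{1-n}$. From $1\le d\le BL$ and $\log(1/r)=DL/\varepsilon$ we get
$$L\eta_2\ge\min\Big\{\frac{\varepsilon}{2B},\ \frac1{B(2N+13+D/\varepsilon)}\Big\}.$$
So this mass is at least a constant $M_*>0$ independent of $L$. By decreasing $s_2$ we obtain any prescribed mass $M\le M_*$.

**Step 4: the subsolutions.** Put $p_i=\sum_{k\in J_i}b_k$ and
$$U^i=\max_{k\in J_i}\Big(g_k+\sum_{l\in J_i,\ l<k}b_l\Big).$$
This function is continuous and psh, and $U^i\le p_i+1$ on $\overline{\mathbb D}^n$.

On each torus $T_k$ we have $g_l=b_l$ for all $l\le N$, so $U^i=p_i$ there. Moreover $b_l=0$ on $T_k$ for $l\ge k$. Hence, for $k\in J_i$, the $k$-th term attains the maximum on $T_k$. By (T1),
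$$(dd^cU^i)^n\ge\sum_{k\in J_i}\beta_k.\tag{5.6}$$

The sequence $(b_k)$ is nonincreasing with values in $[0,1]$. Comparing $Kb_k$ with the sums of $K$ consecutive terms starting or ending at $k$ gives
$$\Big|Kp_i-\sum_{k\le N}b_k\Big|\le K.\tag{5.7}$$
Define
$$\Theta^i=KLU^i-H-\varepsilon\rho\circ\Gamma-(2K+9)L.$$
This is a continuous function $\overline{\mathbb D}^n\to[-\infty,\infty)$, equal to $-\infty$ on $\{Q=0\}$. From (5.1), (5.2) and (5.7) we obtain three estimates:

- $\Theta^i\le-2L-\varepsilon\rho\circ\Gamma$ everywhere, since $KU^i\le p+2K$.
- $\Theta^i\le-(N+2)L<-DL$ on $\{|\xi_1|=1\}$, since there $p=2N$ and $KU^i\le N+2K$.
- $\Theta^i\ge-(3K+17)L>-DL$ on every $T_k$, since there $KU^i\ge p-K$.

By the first two estimates and (5.3), $\Theta^i<\Psi\circ\Gamma$ on the topological boundary of $\mathbb D^n$ and on $\{Q=0\}$. Thus $\{\Theta^i\ge\Psi\circ\Gamma\}$ is a compact subset of $\mathbb D^n\setminus\{Q=0\}$. Put
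$$u^i=\max\{\Psi,\Theta^i\circ\Gamma^{-1}\}\ \text{ on }\Omega,\qquad u^i=\Psi\ \text{ elsewhere}.$$
On $\Omega$ we have
$$(1+\varepsilon)\omega_0+dd^c(\Theta^i\circ\Gamma^{-1})=KL\,dd^c(U^i\circ\Gamma^{-1})\ge0.$$
Properties 1 and 2 follow. By the third estimate and (5.4), $u^i=\Theta^i\circ\Gamma^{-1}$ near every $\Gamma(T_k)$. Property 3 now follows from (5.6).

**Step 5: the depth estimate.** Let $\psi$ and $O$ be as in property 4. On $G=\mathbb D^n\cap\Gamma^{-1}(O)$ consider the psh functions
$$\Phi=\psi\circ\Gamma+H,\qquad w=(2N+7)L+4L(W-N).$$
By (5.5), $(dd^c\Phi)^n\ge(8L)^n\sum_k\beta_k\ge(dd^cw)^n$ on $G$.

By (5.1), $H\le(2N+7)L$. A boundary point of $G$ either lies on $\partial(\mathbb D^n)$, where $W=N$, or is mapped to $\partial O$, where $\limsup\psi\le-4NL$. Since $\psi\le0$ and $W\ge0$, in both cases $\limsup(\Phi-w)\le0$. By (T2), $\Phi\le w$.

On $G\cap\{y\le-1/m_1\}$ we have $W=0$ and $H\ge-7L$. There $\psi\circ\Gamma\le(14-2N)L\le-NL$. ∎

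## 6. Adding blocks

Put $a_j=2^{-j}$ and $\Delta_j=\{z\in\mathbb C:|z-a_j|<e^{-4^j}\}$ for $j\ge1$. These discs have disjoint closures, which avoid $0$.

Take blocks from Proposition 2 with the same $K$ and with parameters $N_j,L_j,B_j,\varepsilon_j,M_j$. Move the $j$-th block by the unitary map that acts on the first two homogeneous coordinates by
$$(Z_0,Z_1)\mapsto(1+a_j^2)^{-1/2}(Z_0-a_jZ_1,\ Z_1+a_jZ_0)$$
and fixes the others. Denote the moved objects by $\Omega_j,S_j,\nu_j^i,\nu_j,u_j^i$.

We always take $\varepsilon_j\le\min\{2^{-j},1/(nB_j^2)\}$ so small that $\Omega_j\subset\Delta_j\times\mathbb C^{n-1}$. This restriction depends only on $n$, $j$ and $B_j$. Properties 2–4 are unchanged, and property 1 becomes
$$\max\{-DL_j,\ \varepsilon_j\ell_j\}\le u_j^i\le0,\qquad\ell_j=\log\frac{|Z_1-a_j|}{\sqrt{1+a_j^2}}-\rho.\tag{6.1}$$

From now on write
$$w^i=\sum_ju_j^i,\qquad\nu^i=\sum_j\nu_j^i,\qquad\nu=\sum_j\nu_j.$$
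The $\Omega_j$ are disjoint and $\sum\varepsilon_j\le1$. By property 2, the partial sums of $w^i$ form a decreasing sequence of $3\omega_0$-psh functions. By (6.1), they converge locally uniformly on each $\Omega_j$. So $w^i$ is $3\omega_0$-psh, and $w^i-u_j^i$ is $\omega_0$-psh on $\Omega_j$. Property 3 gives
$$(3\omega_0+dd^cw^i)^n\ge K^n\nu^i.\tag{6.2}$$
In particular, $\nu$ is finite and non-pluripolar. If $\sum L_j<\infty$, then each $w^i$ is continuous on $\mathbb P^n$.

### Proof of Theorem D

Take $K=1$ and use only the indices $j\ge10$. Let $N_j=2^j$ and $L_j=2^{-j}$, with curves from Lemma 1(i) and any admissible masses. Since $|P_j(0)/Q_j(0)|\le L_j$ and $a_j\to0$, there are points $x_j\in S_j$ with $x_j\to0$.

It suffices to treat the ball $\mathbb B=\{\rho<5\}$. Put
$$O=\{\rho<4\},\qquad\mu=\mathbf 1_O\,\nu,\qquad g=3\rho+w^1-15.$$
The function $g$ is continuous and psh on $\mathbb C^n$. It satisfies $-16\le g\le0$ on $\mathbb B$, and $(dd^cg)^n\ge\nu$ by (6.2). Adding to $g$ the continuous Perron–Bremermann envelope of $-g|_{\partial\mathbb B}$ gives the required subsolution $u$. A bounded solution $\varphi\le0$ with zero boundary values exists by Kołodziej's subsolution theorem [K95].

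Apply property 4 to $\psi=8\varphi-\rho$ on $O$. Since $N_jL_j=1$, it gives $8\varphi(x_j)\le\rho(x_j)-1$ for large $j$. Hence
$$\limsup_j\varphi(x_j)\le-\tfrac18.$$

On the other hand, consider the psh function
$$G(Z)=\sum_{j\ge10}2^{-j}\big(\log|Z_1-a_j|-6\big).$$
All its terms are negative on $\mathbb B$. Thus $G\le-2^j<g$ on $\Omega_j\cap\mathbb B$, and so $(dd^c\max(g,G))^n\ge\mu$. By (T2), $\varphi\ge\max(g,G)$. Therefore
$$\varphi(0)\ge G(0)=-\sum_{j\ge10}2^{-j}(j\log2+6)>-\tfrac1{16}.$$
So $\varphi$ is discontinuous at $0$. ∎

## 7. Projective manifolds

We now work in the Kähler case.

**Lemma 3.** *Let $u\le0$ be $\omega$-psh, and let $\sigma\ne0$ be a positive measure with $\omega_u^n\ge2^n\sigma$. Let $v$ be the potential of $\sigma+(1-\sigma(X))\omega^n$. Then $v\ge u/2-C$ for some constant $C$, and*
$$\omega_v^n(v<-t)\le\frac{\sigma(v<-t)}{\sigma(X)}\quad\text{for all }t.$$

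*Proof.* Choose $T$ so that $Y=\{v<-T\}$ satisfies $2^n\omega^n(Y)<1$. Measures with bounded density have bounded potentials [K98]. So there is a bounded $\omega$-psh function $w\le0$ with $\omega_w^n=(2^n\mathbf 1_Y+c)\omega^n$, where $c>0$.

Put $\psi=(u+w)/2-T$. On $\{v<\psi\}\subset Y$ we have
$$\omega_\psi^n\ge\sigma+(1+2^{-n}c)\omega^n\ge\omega_v^n+2^{-n}c\,\omega^n.$$
By (T4) applied to $v$ and $\max(v,\psi)$, this set has volume zero. Hence $v\ge\psi$ everywhere.

For the second claim, (T4) gives $\omega^n(v<-t)\le\omega_v^n(v<-t)$. Thus
$$\omega_v^n(v<-t)\le\sigma(v<-t)+(1-\sigma(X))\,\omega_v^n(v<-t).\qquad∎$$

### Transfer from $\mathbb P^n$ to $X$

Let $X$ be projective, and choose a finite surjective morphism $\pi:X\to\mathbb P^n$, of degree $q$. Since $\pi^*\mathcal O(1)$ is ample, there are constants $a,b\ge1$ and a smooth function $\gamma\le0$ with
$$\pi^*\omega_0\le a\omega,\qquad\omega\le b\pi^*\omega_0+dd^c\gamma.$$
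Put $\Lambda=(8qb)^n$. As $n\ge2$, we can fix $K$ with
$$K^{n-1}\ge(6a)^n\Lambda.$$

Take any sequence of blocks as in Section 6 with this $K$, and define
$$u_i=\frac{w^i\circ\pi}{3a},\qquad u_0=\frac1K\sum_{i=1}^Ku_i,\qquad\sigma_i=K\Lambda\pi^*\nu^i,\qquad\sigma=\Lambda\pi^*\nu,\qquad\sigma_0=K^{1-n}\sigma,$$
where $1\le i\le K$. Measures are pulled back over the complement of the branch locus, which $\nu$ does not charge. Note that $\sigma=\frac1K\sum_{i=1}^K\sigma_i$.

The $u_i$ are nonpositive and $\omega$-psh, and
$$\omega_{u_i}^n\ge2^n\sigma_i\qquad(0\le i\le K).\tag{7.1}$$
For $i\ge1$ this follows from (6.2) and the choice of $K$. For $i=0$, use $\omega_{u_0}^n\ge K^{-n}\sum_{i\ge1}\omega_{u_i}^n$.

**Lemma 4.** *If $\varphi\in\mathcal E$ and $\omega_\varphi^n\ge\sigma$, then for every $j$,*
$$\omega_\varphi^n\big(\varphi\le\|\gamma\|_\infty-N_jL_j\big)\ge\frac{M_j}{N_jB_j^n}.$$

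*Proof.* Off the branch locus put
$$\psi(x)=\frac1{qb}\sum_{\pi(x')=x}(\varphi+\gamma)(x').$$
This function is nonpositive and $\omega_0$-psh, so it extends as such to $\mathbb P^n$. For each local inverse $\iota$ of $\pi$ we have $\omega_0+dd^c\psi\ge(qb)^{-1}\iota^*(\omega+dd^c\varphi)$. Hence $(\omega_0+dd^c\psi)^n\ge8^n\nu$.

Property 4 with $O=\mathbb P^n$ gives $\psi\le-N_jL_j$ on $S_j$. So every point of $S_j$ outside the branch locus has a preimage where $\varphi+\gamma\le-N_jL_j$. The set in the statement therefore has $\sigma$-measure at least $\nu_j(S_j)\ge M_j/(N_jB_j^n)$. ∎

### Proof of Theorem C

Take $L_j=2^{-j-1}$ and $N_j=4^jD$, with curves from Lemma 1(i) and any admissible masses. Since $\sum L_j<\infty$, the $u_i$ are continuous. By (7.1), the measure $\mu=\frac1K\sum_{i\ge1}\omega_{u_i}^n$ satisfies
$$\sigma\le\mu\le K^{n-1}\omega_{u_0}^n.$$
Since $N_jL_j\to\infty$, Lemma 4 shows that its potential is unbounded.

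For the last assertion, put $t_l=(1+\varepsilon)^{-l}$ and $\mu^{(l)}=t_l\mu+(1-t_l)\omega^n$. The potential of $\mu^{(0)}$ is unbounded. By Lemma 3, the potential of $\mu^{(l)}$ is bounded once $t_l\le2^{-n}K^{1-n}$. Let $l\ge1$ be the first index for which it is bounded. Then $\mu'=\mu^{(l-1)}\le(1+\varepsilon)\mu^{(l)}$ has an unbounded potential. ∎

### Proof of Theorem B

Suppose $h$ is doubling. Then $h(ct)\le Cc^m(1+h(t))$ for some $C,m\ge1$ and all $c\ge1$, $t\ge0$. The weight
$$\tilde h(t)=\int_1^\infty h(ct)\,c^{-m-2}\,dc$$
satisfies $\tilde h(ct)\le c^{m+1}\tilde h(t)$ for $c\ge1$, and $h/(m+1)\le\tilde h\le C(1+h)$. Theorem 0 for $\tilde h$ gives (b) and (c). Each of (b) and (c) implies both (d) and (e).

It remains to show that (d) and (e) fail when $h$ is not doubling. We choose the blocks inductively. At step $j$, make the following choices in order.

1. Put $N_j=Dj^2$, and take $B_j=B(N_j)$ from Lemma 1(ii).
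2. Choose $\varepsilon_j$ as in Section 6, and so small that $\varepsilon_j\ell_j\ge-2^{-j}$ on the supports of $\nu_1,\dots,\nu_{j-1}$. This fixes the constant $M_{*,j}$ of Proposition 2.
3. Choose a large $t_j$ and a multiple $L_j$ of $L_0$ such that
$$h(2t_j)\ge4^jN_jB_j^n\,h(t_j),\qquad jL_j\le t_j\le2jL_j,$$
$$L_j\ge1+\sum_{l<j}L_l,\qquad M_j:=\frac{2^{-j}}{h(t_j)}\le M_{*,j}.$$

The last choice is possible because $h$ is not doubling and because $B_j$ and $M_{*,j}$ do not depend on $L_j$.

For $0\le i\le K$, let $v_i$ be the potential of $\mu_i=\sigma_i+(1-\sigma_i(X))\omega^n$. Let $\varphi$ be the potential of
$$\mu=\frac1K\sum_{i=1}^K\mu_i=\sigma+(1-\sigma(X))\omega^n\le K^{n-1}\mu_0.$$
Fix any $c>0$.

By (6.1) and our choices, on $\operatorname{supp}\nu_j$ each $w^i$ is at least $-D\sum_{l\le j}L_l-1\ge-2DL_j$. Hence $u_i\ge-2DL_j$ on $\pi^{-1}(\operatorname{supp}\nu_j)$ for $0\le i\le K$. By (7.1) and both parts of Lemma 3,
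$$\int_Xh(-cv_i)\,d\mu_i\le\frac1{\sigma_i(X)}\int_Xh(-cv_i)\,d\sigma_i\le C\sum_jM_j\,h\big(c(DL_j+C)\big).$$
For large $j$ we have $c(DL_j+C)\le jL_j\le t_j$, so the $j$-th term is at most $2^{-j}$. The integral is finite.

For large $j$ we also have $c(N_jL_j-\|\gamma\|_\infty)\ge2t_j$, because $N_jL_j\ge jt_j$. Lemma 4 then gives
$$\int_Xh(-c\varphi)\,d\mu\ge\frac{M_j\,h(2t_j)}{N_jB_j^n}\ge2^j$$
for all large $j$. This integral is infinite.

Taking $c=1$, we obtain $\mu_0,\dots,\mu_K\in\mathcal R_h$ and $\mu\notin\mathcal R_h$. So (d) and (e) both fail. ∎

**Remark.** The constant $c>0$ was arbitrary. Convexity and stability under domination therefore also fail for the Orlicz-type ranges $\bigcup_c\mathcal R_{h(c\,\cdot)}$ and $\bigcap_c\mathcal R_{h(c\,\cdot)}$ whenever $h$ is not doubling. For the same reason, the failure does not depend on the normalization of $\sup_X\varphi$.

## References

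- [BEGZ] S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, *Monge–Ampère equations in big cohomology classes*, Acta Math. 205 (2010).
- [BGZ] S. Benelkourchi, V. Guedj, A. Zeriahi, *A priori estimates for weak solutions of complex Monge–Ampère equations*, arXiv:0704.0866.
- [DDL1] T. Darvas, E. Di Nezza, C. H. Lu, *Monotonicity of nonpluripolar products and complex Monge–Ampère equations with prescribed singularity*, Anal. PDE 11 (2018).
- [DDL2] T. Darvas, E. Di Nezza, C. H. Lu, *Log-concavity of volume and complex Monge–Ampère equations with prescribed singularity*, Math. Ann. 379 (2021).
- [DDL3] T. Darvas, E. Di Nezza, C. H. Lu, *Relative pluripotential theory on compact Kähler manifolds*, arXiv:2303.11584.
- [DGZ] S. Dinew, V. Guedj, A. Zeriahi, *Open problems in pluripotential theory*, Complex Var. Elliptic Equ. 61 (2016).
- [DV] Do Duc Thai, D.-V. Vu, *Complex Monge–Ampère equations with solutions in finite energy classes*, arXiv:2010.08619.
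- [GZ] V. Guedj, A. Zeriahi, *The weighted Monge–Ampère energy of quasiplurisubharmonic functions*, J. Funct. Anal. 250 (2007).
- [GZb] V. Guedj, A. Zeriahi, *Degenerate Complex Monge–Ampère Equations*, EMS, 2017.
- [HDLH] Dao Huy Hoang, Nguyen Quang Dieu, Tang Van Long, Tran Duc Hieu, *Continuous Dirichlet solvability for complex Monge–Ampère measures on bounded domains in $\mathbb C^n$*, arXiv:2612.08986.
- [K95] S. Kołodziej, *The range of the complex Monge–Ampère operator II*, Indiana Univ. Math. J. 44 (1995).
- [K98] S. Kołodziej, *The complex Monge–Ampère equation*, Acta Math. 180 (1998).
- [K05] S. Kołodziej, *The set of measures given by bounded solutions of the complex Monge–Ampère equation on compact Kähler manifolds*, J. London Math. Soc. 72 (2005).
- [KN] S. Kołodziej, N. C. Nguyen, *A remark on the continuous subsolution problem for the complex Monge–Ampère equation*, Acta Math. Vietnam. 45 (2020).
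- [V] D.-V. Vu, *Monge–Ampère measures of bounded potentials*, arXiv:2304.07876, version of April 2023.
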